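\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\Delta}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\newtheorem{them}{Theorem}[section]
\newtheorem{lem}[them]{Lemma}
\newtheorem{coro}[them]{Corollary}
\newtheorem{pro}[them]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Solutions of competitive Liouville systems]
{Classification of solutions of competitive Liouville systems in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the system
\[-\D u_1=2e^{u_1}-pe^{u_2},\qquad -\D u_2=-qe^{u_1}+2e^{u_2}\quad\text{in }\R^2,\]
which is the $SU(3)$ Toda system when $p=q=1$. For all other $p,q\in(0,1]$ we
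prove that every solution with $\int_{\R^2}e^{u_i}<\infty$ is radially symmetric,
is nondegenerate, and is determined by its masses up to translation and dilation.
The bound $1$ is sharp: for $0<p<1$ and $q$ slightly larger than $1$ there are
nonradial solutions. The proof of symmetry uses neither moving planes nor
complete integrability.
\end{abstract}
\maketitle

\section{Introduction}
Let $p,q>0$. The competitive Liouville system with two components is
\begin{equation}\label{sys}
-\D u_i=\sum_{j=1}^2a_{ij}e^{u_j}\quad\text{in }\R^2,\qquad
A=(a_{ij})=\begin{pmatrix}2&-p\\-q&2\end{pmatrix}.
\end{equation}
Any $2\times2$ matrix with positive diagonal and negative off-diagonal entries can
be brought to this form by adding constants to $u_1,u_2$. By a \emph{solution} we
mean a $C^2$ solution with finite masses
\begin{equation}\label{mass}
\sigma_i=\frac1{4\pi}\int_{\R^2}e^{u_i}<\infty,\qquad i=1,2.
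\end{equation}
We identify $\R^2$ with $\C$. Translations and the dilations
$u_i(z)\mapsto u_i(\lambda z)+2\log\lambda$ preserve both (\ref{sys}) and the masses.

Chen and Li \cite{CL} showed that the finite mass solutions of the Liouville
equation are radial. Their theorem has been extended to systems in two ways. When
the coefficients are nonnegative, the maximum principle is available. In this
case Chanillo--Kiessling \cite{CK} and Chipot--Shafrir--Wolansky \cite{CSW} proved
radial symmetry, and Lin--Zhang \cite{LZ} proved uniqueness for symmetric matrices.
When the matrix is a Cartan matrix, the system is integrable. Jost and Wang
\cite{JW} used this to obtain all solutions of the $SU(N+1)$ Toda system from
rational curves, and Lin--Wei--Ye \cite{LWY} added a singular source. For
$p=q=1$ the solutions form a manifold of dimension $8$, and most of them are not
radial.

As pointed out in \cite{JW}, the first method does not apply to negative
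coefficients. The second applies only to isolated matrices. For other competitive
systems the known results concern special solutions. Poliakovsky and Tarantello
\cite{PT} determined the masses of the radial solutions for $p=q$, also with a
source, and indicated that their method covers $p\ne q$. Gladiali--Grossi--Wei
\cite{GGW} and Battaglia--Gladiali--Grossi \cite{BGG} constructed radial and
nonradial solutions by bifurcation. We know of no classification of all solutions
for a competitive matrix which is not a Cartan matrix.

Here we give such a classification for all systems lying between two uncoupled
Liouville equations and the Toda system, that is, for
\begin{equation}\label{H}
0<p\le1,\qquad 0<q\le1,\qquad (p,q)\ne(1,1).
\end{equation}
Set
\begin{gather*}
f(\sigma)=q\sigma_1(\sigma_1-1)+p\sigma_2(\sigma_2-1)-pq\,\sigma_1\sigma_2,\\
\Gamma=\{\sigma\in\R^2:\ f(\sigma)=0,\ \ 1<\sigma_1<1+p,\ \ 1<\sigma_2<1+q\}.
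\end{gather*}
The set $\Gamma$ is an open arc of an ellipse.

\begin{them}\label{Main1}
Assume (\ref{H}).
\begin{enumerate}
\item[(i)] Every solution of (\ref{sys}) is radially symmetric about some point.
\item[(ii)] The masses of every solution lie on $\Gamma$. Each $\sigma\in\Gamma$
belongs to exactly one solution, up to translation and dilation.
\item[(iii)] Every solution is nondegenerate: the bounded solutions of the linearized
system are the linear combinations of $\partial_xu$, $\partial_yu$ and
$z\cdot\nabla u+(2,2)$.
\end{enumerate}
\end{them}

So the solution space has dimension $4$, while at the two corners $(p,q)=(0,0)$ and
$(1,1)$ it has dimension $6$ and $8$. The new assertions are the symmetry, the
uniqueness and the nondegeneracy. For the range of the \emph{radial} masses we refer
to \cite{PT}, although we include a short proof.

The square (\ref{H}) cannot be enlarged across any point of the sides $q=1$ and
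$p=1$.

\begin{them}\label{Main2}
If $p,q>0$, $\max\{p,q\}>1$ and $p+q+2pq<4$, then (\ref{sys}) has solutions which
are not radially symmetric about any point.
\end{them}

The main point is that two differentiations turn the linearized system into a
single equation,
\begin{equation}\label{key}
-2\partial\big(e^{u_1+u_2}\,\db\theta\big)
+e^{u_1+u_2}\big((1-q)e^{u_1}+(1-p)e^{u_2}\big)\theta=0 .
\end{equation}
Its potential is positive under (\ref{H}) and vanishes for the Toda system. This
bounds the nullity of every solution, radial or not, by $3$ or by $4$, depending
on its decay. Nullity $3$ forces radial symmetry. Nullity $4$ is then excluded by
a continuity argument in the masses.

The first differentiation is the computation behind Matsushima's theorem; for
coupled K\"ahler--Einstein metrics see \cite{HW}. The second is a Laplace
transformation of a Schr\"odinger operator, as in \cite{NV}. We also recall a
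ladder of this kind from recent work of S.~Lin, H.~Wang and G.~Xu on eigenvalues of
the two-sphere. None of these results is used below.

Competitive systems arise as limits of non-abelian Chern--Simons models, see
\cite{PT}. Our results concern two components. The classification for more
components, and for parameters outside the square, remains open.

\section{Analytic aspects of the system}
In this section we determine the behavior of solutions at infinity, prove a
compactness result and describe the radial solutions. Throughout, $p,q>0$ and
$pq<4$. We write $\rho_i=e^{u_i}$, $\one=(1,1)$, and $D_R(y)$ for a disc.
Exponentials and products of vectors are taken componentwise. The formula
\[\langle y,y'\rangle=y^T\diag(q,p)A^{-1}y'\]
defines an inner product on $\R^2$, and
$\langle A\rho,y\rangle=q\rho_1y_1+p\rho_2y_2$.

Each component of a solution satisfies $-\D u_i\le2e^{u_i}$. We may therefore use
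the mean value inequality of Bandle \cite{Ba} and Suzuki \cite{Su}.

\begin{lem}\label{BS}
If $v\in C^2$ and $-\D v\le 2e^v$ in $D_R(y)$, then
\[\int_{D_R(y)}e^v\ge4\pi\,\frac{R^2e^{v(y)}}{4+R^2e^{v(y)}}.\]
\end{lem}

The translations, dilations and rotations have the generators
\[Z_1=\partial_xu,\quad Z_2=\partial_yu,\quad Z_3=z\cdot\nabla u+2\cdot\one,\quad
Z_4=x\partial_yu-y\partial_xu .\]
They give the following Rellich--Pohozaev identities.

\begin{pro}\label{RP}
Let $u:\R^2\to\R^2$ be smooth, with $|z|^2\rho_i\to0$ and
\begin{equation}\label{grad}
\nabla u_i=-2(1+b_i)\frac z{|z|^2}+o(|z|^{-1})\quad\text{as }|z|\to\infty
\end{equation}
for some $b\in\R^2$. Then
$\lim_{R\to\infty}\int_{D_R(0)}\langle\D u+A\rho,Z_l\rangle$ equals
$8\pi f(A^{-1}(\one+b))$ for $l=3$, and equals $0$ for $l=1,2,4$.
\end{pro}
\begin{proof}
We have $Z_l=Y\cdot\nabla u+(\dv Y)\one$ with $Y=1,i,z,iz$ respectively. The
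integrand is the divergence of
\[\langle\nabla u,Y\cdot\nabla u\rangle-\tfrac12\langle\nabla u,\nabla u\rangle Y
+(q\rho_1+p\rho_2)Y+(\dv Y)\nabla\langle u,\one\rangle .\]
By (\ref{grad}) the flux through $\partial D_R(0)$ tends to $0$ unless $Y=z$. For
$Y=z$ it tends to $4\pi\langle\beta,\beta-2\cdot\one\rangle=8\pi f(A^{-1}\beta)$,
where $\beta=\one+b$.
\end{proof}

From now on we set $b=A\sigma-\one$. Note that $\nabla f(\sigma)=(qb_1,pb_2)$.

\begin{lem}\label{asym}
A solution satisfies $f(\sigma)=0$, $b_i>0$ and $\sigma_i>1$. Moreover
\begin{equation}\label{green}
\nabla u(z)=-\frac1{2\pi}\int_{\R^2}\frac{z-y}{|z-y|^2}\,A\rho(y)\,dy,
\end{equation}
(\ref{grad}) holds, and $u_i+2(1+b_i)\log|z|$ has a finite limit at infinity.
\end{lem}
\begin{proof}
Lemma \ref{BS} on $D_{|z|/2}(z)$ gives $|z|^2\rho_i\to0$. The potential
\[-\frac1{2\pi}\int\big(\log|z-y|-\log(1+|y|)\big)A\rho(y)\,dy\]
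is therefore $O(\log(2+|z|))$. Its difference from $u$ is harmonic and bounded
above by $C\log(2+|z|)$, hence constant. This gives (\ref{green}), then
(\ref{grad}), and then $f(\sigma)=0$ by Proposition \ref{RP}.

By (\ref{grad}) and (\ref{mass}) we have $b_i\ge0$, and $b\ne0$ because
$f(A^{-1}\one)<0$. Suppose that $b_1=0<b_2$. For large $r$ the circular mean of
$u_1$ satisfies
\[r\bar u_1'(r)=-2+\frac1{2\pi}\int_{|y|>r}(2\rho_1-p\rho_2)\ge-2-Cr^{-b_2}.\]
Thus $\bar u_1\ge-2\log r-C$, and Jensen's inequality contradicts (\ref{mass}).
So $b_1,b_2>0$. Now $\rho=O(|z|^{-2-\delta})$ for some $\delta>0$, and the
existence of the limit follows from the potential representation.

Finally we use Ding's argument (see \cite{CL}). Let $\Omega_t=\{u_i>t\}$ and
$m(t)=\int_{\Omega_t}\rho_i$. For almost every $t<\max u_i$,
\[\int_{\partial\Omega_t}|\nabla u_i|=\int_{\Omega_t}(-\D u_i)<2m(t),\qquad
-m'(t)\ge e^t\int_{\partial\Omega_t}|\nabla u_i|^{-1}.\]
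Hence $-(m^2)'>e^t|\partial\Omega_t|^2\ge4\pi e^t|\Omega_t|$. Integration in $t$
gives $\sigma_i^2>\sigma_i$.
\end{proof}

The masses therefore lie on the arc
\[\cA=\{\sigma:\ f(\sigma)=0,\ b_1>0,\ b_2>0\}\]
of the ellipse $f=0$. This arc is the graph of a strictly decreasing concave
function $\sigma_2(\sigma_1)$. Along it $b_1$ increases and $b_2$ decreases
strictly with $\sigma_1$. It contains the point
\[\sigma^\circ=\frac2{4-pq}\,(2+p,\,2+q),\]
at which $b=\one$. At every other point of $\cA$ one of the $b_i$ is larger and the
other is smaller than $1$. The masses $\sigma^\circ$ belong to the \emph{round}
solutions
\begin{equation}\label{round}
e^{u_i}=\sigma_i^\circ\,\frac{4\lambda^2}{(1+\lambda^2|z-z_0|^2)^2}.
\end{equation}

\begin{lem}\label{arc}
Assume (\ref{H}). Then $\Gamma=\{\sigma\in\cA:\sigma_1<1+p,\ \sigma_2<1+q\}$ and
$\sigma^\circ\in\Gamma$. A solution with $b_1+b_2>2$ has $\sigma\in\Gamma$. Every
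solution has $b_1+b_2<3$.
\end{lem}
\begin{proof}
If $0<\sigma_2<1+q$, then $f(1,\sigma_2)=p\sigma_2(\sigma_2-1-q)<0$. So $1$ lies
between the two roots of $f(\cdot,\sigma_2)$, and for such a root the conditions
$\sigma_1>1$ and $b_1>0$ are equivalent. Together with the symmetric statement,
this proves the first claim. The second follows from
\[(4-pq)(1+p-\sigma_1^\circ)=p(2-q-pq)>0\]
and the symmetric identity.

Suppose that a solution has $b_1+b_2>2$. By symmetry let $\sigma_1<\sigma_1^\circ$.
We must show $\sigma_2<1+q$. The roots of $f(\cdot,1+q)$ are $1$ and $p(1+q)$, and
\[\sigma^+=\big(\max\{1,p(1+q)\},\,1+q\big)\]
lies in the closure of $\cA$, to the left of $\sigma^\circ$. If $\sigma_2\ge1+q$,
then $1<\sigma_1\le\sigma_1^+$, so $\sigma_1^+=p(1+q)$. The function
\[b_1+b_2=(2-q)\sigma_1+(2-p)\sigma_2-2\]
is concave in $\sigma_1$ along $\cA$. It equals $2$ at $\sigma^\circ$, and it equals
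$2q+p(1-q^2)\le2$ at $\sigma^+$. Hence it is at most $2$ for
$\sigma_1\le\sigma_1^+$, a contradiction.

On $\Gamma$ we have $b_2=2\sigma_2-q\sigma_1-1<1+q\le2$, and likewise $b_1<2$. Since
$\min b_i\le1$, the last claim follows.
\end{proof}

Next we show that no blow-up occurs over $\Gamma$.

\begin{pro}\label{cpt}
Assume (\ref{H}), and let $u^k$ be solutions whose masses converge to
$\sigma\in\Gamma$. After translations and dilations, a subsequence converges in
$C^1_{\rm loc}$ to a solution with masses $\sigma$, and
$\rho_i^k\le C(1+|z|)^{-2-\delta}$ with $C,\delta>0$ independent of $k$.
\end{pro}
\begin{proof}
Let $y_i^k$ be a maximum point of $u_i^k$ and $\lambda_i^k=e^{-u_i^k(y_i^k)/2}$. We
normalize so that $y_1^k=0$ and $\max\{\lambda_1^k,\lambda_2^k,|y_2^k|\}=1$, and
assume $y_i^k\to y_i$, $\lambda_i^k\to\lambda_i$.

Suppose first that $\lambda_1,\lambda_2>0$. Then $\rho^k$ is bounded, and so is
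$\nabla u^k$ by (\ref{green}). A subsequence converges to a solution with masses
$\sigma'_i\le\sigma_i$. Both points lie on the decreasing graph $\cA$, so
$\sigma'=\sigma$ and no mass escapes to infinity. For a large $R$, for
$r=|z|\ge R$ and for large $k$, Lemma \ref{BS} and (\ref{green}) now give
$\rho^k\le Cr^{-2}$ and $|\nabla u^k|\le C/r$. Moreover the circular means satisfy
$r(\bar u_i^k)'\le-2-b_i$. The uniform decay follows.

It remains to exclude that some $\lambda_i$ vanishes. After exchanging the indices
and translating, we may assume $\lambda_1=0$. Let $S=\{y_i:\lambda_i=0\}$. If
$\lambda_2=0$, then $|y_2|=1$.

By Lemma \ref{BS}, $\rho_i^k$ carries mass at least $4\pi-o(1)$ near any point at
which it is unbounded. As $\sigma_i<2$, there is at most one such point, and it is
$y_i$. Thus $\rho_2^k$ is bounded near $0$, and by (\ref{green}) $\nabla u^k$ is
locally bounded off $S$. Along a subsequence, $u_1^k$ either converges or tends to
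$-\infty$, locally uniformly off $S$. A finite limit would satisfy
$r\bar u_1'\le-4+Cr^2$ for small $r$, and its exponential would not be integrable.
Hence
\[\rho_1^k\rightharpoonup\mu_1\delta_0\ \text{ with }\mu_1\ge4\pi,\qquad
\rho_1^k\to0\ \text{ in }L^3_{\rm loc}(\C\setminus\{0\}).\]

\emph{Case 1: $\lambda_2>0$.} The densities $\rho_2^k$ are bounded. By Lemma
\ref{BS} their mass in $D_1(y_2^k)$ is bounded below. So a subsequence of $u_2^k$
converges off $0$ to a solution of
\[-\D u_2=2e^{u_2}-4\pi\alpha\delta_0,\qquad \alpha=q\mu_1/4\pi\ge q,\]
with $e^{u_2}$ bounded and integrable. By Prajapat--Tarantello \cite{PrT}, such a
solution has $\int e^{u_2}=4\pi(1+\alpha)$. Then $\sigma_2\ge1+q$, a contradiction.

\emph{Case 2: $\lambda_2=0$.} As above,
$\rho_2^k\rightharpoonup\mu_2\delta_{y_2}$ with $\mu_2\ge4\pi$, and $\rho_2^k\to0$ in
$L^3_{\rm loc}(\C\setminus\{y_2\})$. Let $D=D_{1/2}(0)$. Then
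\[\int_D\rho_1^k\nabla u_1^k=\int_{\partial D}\rho_1^k\,\nu\to0 .\]
Insert (\ref{green}) on the left. The contribution of $\rho_1^k|_D$ vanishes by
antisymmetry, and that of $\rho_1^k|_{\C\setminus D}$ tends to $0$. The contribution
of $\rho_2^k$ tends to $-p\mu_1\mu_2\,y_2/2\pi\ne0$. This is a contradiction.
\end{proof}

Finally, let $u^t$, $t\in\R$, be the radial solution of the equations (\ref{sys})
with $u^t(0)=(0,-t)$. Up to dilation these are all the solutions which are radial
about $0$. We denote the masses of $u^t$ by $\sigma(t)$.

\begin{lem}\label{radial}
Each $u^t$ is an entire solution with finite masses, and $\sigma(t)$ is $C^1$. If
$\sigma'(t)=0$, then $\partial_tu^t$ is bounded. Let $\gamma=1+q$ and $t\to+\infty$.
\begin{enumerate}
\item[(a)] If $p\le1$, then after suitable dilations
$r^2\rho_2\to\gamma^2\sech^2(\gamma\log r)$, locally uniformly for $r>0$.
\item[(b)] If $p,q\le1$, then $\sigma_2(t)\to1+q$.
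\end{enumerate}
\end{lem}
\begin{proof}
Put $s=\log r$, $X_i=r^2\rho_i$ and $\tau_i(s)=\frac1{4\pi}\int_{|z|<r}\rho_i$. Then
\begin{equation}\label{ode}
\tau_i'=\tfrac12X_i,\qquad X_i'=2\big(1-(A\tau)_i\big)X_i,\qquad
4f(\tau)+qX_1+pX_2=0,
\end{equation}
where the last relation follows from the first two. So $\tau$ and $X$ are bounded,
and $u^t$ is a solution. By Lemma \ref{asym}, at a large time $X$ is small and
$1-(A\tau)_i<0$. These conditions persist for later times and nearby $t$. Hence $X$
decays exponentially, locally uniformly in $t$. The linearized equation then gives
$\psi=\partial_tu^t=O(s)$ as $s\to\infty$, and $4\pi\sigma'(t)=\int\rho\psi$. If this
integral vanishes, then $d\psi/ds$ decays exponentially and $\psi$ is bounded.

(a) As $t\to+\infty$, $\rho_2\to0$ and $u_1$ converges locally to a solution of
$-\D u_1=2e^{u_1}$. So there are $s_1=s_1(t)$ with $\tau(s_1)\to(1,0)$ and
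$X(s_1)\to0$. Define $s_2$ by $\tau_2(s_2)=\frac12$. On $[s_1,s_2]$ we have
$1-(A\tau)_1\le-\frac12+o(1)$. Hence $X_1(s_2)\to0$ and $\tau_1(s_2)\to1$. By
continuous dependence, $(\tau,X)(s_2+\cdot)$ converges to the solution of
(\ref{ode}) with $\tau_1=1$, $X_1=0$ and $\tau_2'=2\tau_2(\gamma-\tau_2)$. Up to a
shift in $s$, this solution has $X_2=\gamma^2\sech^2(\gamma s)$.

(b) By the proof of (a) there are $s_3$ with $\tau(s_3)\to(1,1+q)$ and $X(s_3)\to0$.
The roots of $f(\cdot,1+q)$ are at most $2$, and $f(\tau)\le0$. So for a small
$\varepsilon>0$ and large $t$, we have $\tau_1\le\frac94$ as long as $s\ge s_3$ and
$\tau_2\le1+q+\varepsilon$. In this range $1-(A\tau)_2\le-\frac12$, so $\tau_2$
increases by at most $X_2(s_3)=o(1)$. Therefore the range is never left, and
$\sigma_2(t)\to1+q$.
\end{proof}

\section{Geometric aspects of the linearized system}
Let $u$ be a solution, not assumed to be radial. Let $\cK$ be the space of bounded
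complex solutions of
\begin{equation}\label{lin}
-\D\psi=A(\rho\psi).
\end{equation}
We call its elements Jacobi fields, and $\dim_\C\cK$ the nullity of $u$. In this
section we attach to a Jacobi field two vector fields and a section of the square
of the tangent bundle, and use them to estimate the nullity. We write
$\partial=\partial_z$ and $\db=\partial_{\bar z}$, so that $\D=4\partial\db$.

The functions $Z_1,\dots,Z_4$ are Jacobi fields. By (\ref{grad}), $Z_1$ and $Z_2$
are independent, $Z_3\to-2b\ne0$ at infinity, and the other three tend to $0$.
So $Z_1,Z_2,Z_3$ are independent. A relation among all four fields must express
$Z_4$ through $Z_1$ and $Z_2$, which means that $u$ is invariant under the
rotations about some point. Thus
\begin{equation}\label{crit}
u\text{ is nonradial}\iff Z_1,\dots,Z_4\text{ are linearly independent.}
\end{equation}

\subsection{From Jacobi fields to vector fields}
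For $\psi\in\cK$ define
\[\eta=A^{-1}\db\psi,\qquad \xi_i=\frac{\eta_i}{\rho_i},\qquad
\omega_i=\rho_i\db\xi_i=\db\eta_i-\eta_i\,\db u_i .\]
Under a holomorphic change of coordinate, with $u_i$ transforming as the logarithm
of a metric, $\eta_i$ is a $(0,1)$-form, $\xi_i$ is a vector field, and $\omega_i$ is
the coefficient of $d\bar z^2$. Equation (\ref{lin}) reads
\begin{equation}\label{eta}
-4\partial\eta_i=\rho_i\psi_i .
\end{equation}
Using (\ref{eta}), $\db\psi=A\eta$ and (\ref{sys}), we find
\begin{align*}
-4\partial\omega_i&=\db(\rho_i\psi_i)-\rho_i\psi_i\,\db u_i+\eta_i\D u_i\\
&=\rho_i(A\eta)_i-(A\rho)_i\eta_i=\sum_ja_{ij}\rho_i\rho_j(\xi_j-\xi_i).
\end{align*}
The diagonal entries have dropped out. With $w=\rho_1\rho_2$ and
$\zeta=\xi_1-\xi_2$ we obtain
\[-4\partial\omega_1=p\,w\zeta,\qquad -4\partial\omega_2=-q\,w\zeta .\]
So $q\omega_1+p\omega_2$ is antiholomorphic. Interior estimates for (\ref{lin})
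give $\eta=O(|z|^{-1})$ and $\omega_i=O(|z|^{-2})$. Hence $q\omega_1+p\omega_2=0$,
and we can write
\[\omega_1=p\,w\theta,\qquad\omega_2=-q\,w\theta .\]
The function $\theta$ is the coefficient of a section of the square of the
holomorphic tangent bundle. In particular $w|\theta|^2$ does not depend on the
coordinate.

\subsection{From vector fields to a scalar equation}
In terms of $\theta$ the equations above become
\begin{equation}\label{dirac}
\zeta=-4\big(\partial\theta+\theta\,\partial\log w\big),\qquad
\db\zeta=(q\rho_1+p\rho_2)\theta .
\end{equation}
Apply $\db$ to the first one, and use $-\D\log w=(2-q)\rho_1+(2-p)\rho_2$. Comparing
with the second gives
\begin{equation}\label{theta}
-4\partial(w\,\db\theta)+wV\theta=0,\qquad V=2(1-q)\rho_1+2(1-p)\rho_2,
\end{equation}
which is (\ref{key}).

\begin{lem}\label{van}
Assume (\ref{H}). If $\psi\in\cK$ and $w|\theta|^2$ is bounded, then
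\begin{equation}\label{hol}
\psi_i=P'+P\,\partial u_i,\qquad i=1,2,
\end{equation}
for a polynomial $P(z)$. Its degree is at most $1$ if $b\ne\one$, and at most $2$ if
$b=\one$.
\end{lem}
\begin{proof}
Multiply (\ref{theta}) by $\chi^2\bar\theta$, where $\chi$ is a real cut-off
function. Integration by parts and Young's inequality give
\begin{equation}\label{cacc}
2\int\chi^2w|\db\theta|^2+\int\chi^2wV|\theta|^2\le2\int|\nabla\chi|^2w|\theta|^2 .
\end{equation}
In the plane we can let $\chi\to1$ with $\int|\nabla\chi|^2\to0$. As $V>0$, we get
$\theta=0$. Then $\db\xi_i=0$, and $\zeta=0$ by (\ref{dirac}). So
$P=-4\xi_1=-4\xi_2$ is entire. It has polynomial growth, so it is a polynomial, and
(\ref{eta}) becomes (\ref{hol}). If $P$ is monic of degree $d$, then
$\psi_i=(d-1-b_i+o(1))z^{d-1}$ by (\ref{grad}). For $d\ge2$ this is bounded only if
$b_1=b_2=d-1$. On $\cA$ this means $b=\one$ and $d=2$.
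\end{proof}

\subsection{From the scalar equation to the nullity}
It remains to control $w|\theta|^2$ at infinity.

\begin{pro}\label{null}
Assume (\ref{H}). Every solution has nullity at most $4$. The nullity is $3$ if
$b_1+b_2\le2$, and also if the solution is radial.
\end{pro}
\begin{proof}
If $b=\one$, then $u$ and $\psi$ are bounded near infinity in the coordinate $1/z$,
hence smooth there. So $w|\theta|^2$ is bounded, and Lemma \ref{van} gives
$\dim\cK\le3$.

Let $b\ne\one$. Put $B=b_1+b_2$ and choose $j$ with $b_j>1$. Then $B<2b_j$, and
$B<3$ by Lemma \ref{arc}. Since $\rho_j\psi_j=O(|z|^{-2-2b_j})$, the moments
\[M_l(\psi)=\int_{\R^2}\bar z^{\,l}\rho_j\psi_j,\qquad l=0,1,2,\]
converge. The circular means of $\psi$ are bounded, so $\int A(\rho\psi)=0$ and
$M_0(\psi)=0$. Set $n=2$ if $B\le2$, and $n=3$ if $B>2$. Suppose that $M_l(\psi)=0$
for $1\le l<n$. The Cauchy formula for (\ref{eta}) then gives
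\[\eta_j(z)=-\frac1{4\pi}\int\frac{\rho_j\psi_j(y)}{\bar z-\bar y}\,dy
=-\frac1{4\pi\bar z^{\,n}}\int\frac{\bar y^{\,n}\rho_j\psi_j(y)}{\bar z-\bar y}\,dy .\]
For $n=2$ the last integral is $O(|z|^{-1})$. For $n=3$ it is $O(|z|^{-a})$ for every
$a<\min\{1,2b_j-2\}$, in particular for $a=B-2$. In both cases
\[\eta_j=O(|z|^{-1-B}).\]
The right side of (\ref{eta}) is $O(|z|^{-2-2b_j})$, and its gradient is
$O(|z|^{-3-2b_j})$. Interior estimates on $D_{|z|/2}(z)$ yield
$\nabla\eta_j=O(|z|^{-2-B})$, and hence $\omega_j=O(|z|^{-2-B})$. Since $w$ is
comparable to $|z|^{-4-2B}$, the function $w|\theta|^2$, a constant multiple of
$|\omega_j|^2/w$, is bounded. By Lemma \ref{van}, $\psi$ lies in the span of
$\partial u$ and $z\partial u+\one$. We have imposed $n-1$ linear conditions, so
$\dim\cK\le n+1$. This proves the first two claims.

Let $u$ be radial about $0$. The real Jacobi fields modulo the span of
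$Z_1,Z_2,Z_3$ form a real representation of the rotation group of dimension at most
one, which must be trivial. By averaging, every class contains a radial field
$\psi$. For such a field $M_1(\psi)=M_2(\psi)=0$. So $\psi$ is a combination of
$\partial u=\frac12(Z_1-iZ_2)$ and $z\partial u+\one=\frac12Z_3$, and its class is
zero.
\end{proof}

\noindent{\it Remark.} For the Toda system $V=0$, and $b=\one$ by \cite{JW}. Then
(\ref{cacc}) shows that $\theta$ is holomorphic, hence a polynomial of degree at most
$4$. These five parameters and the three of $P$ account for the dimension $8$ found
in \cite{JW}.

\section{Proof of Main Theorems}
We first transfer the problem to the unit sphere $S^2=\C\cup\{\infty\}$. For
$b_1,b_2>0$ write $u=v-(\one+b)\log(1+|z|^2)$. Then (\ref{sys}) becomes
\begin{equation}\label{sph}
\D_{S^2}v+A(h_be^v)=\one+b,\qquad h_{b,i}=\tfrac14(1+|z|^2)^{1-b_i}.
\end{equation}
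Locally in $b$, the weight $h_b$ is a $C^1$ function of $b$ with values in
$L^m(S^2)$ for some $m>1$. By Lemma \ref{asym}, the solutions with exponents $b$
correspond to the solutions $v\in W^{2,m}(S^2)\subset C(S^2)$ of (\ref{sph}). The
linearization
\[L_u=\D_{S^2}+A\diag(h_be^v):\ W^{2,m}\to L^m\]
is Fredholm of index $0$, and it is symmetric for the pairing
$\int\langle\cdot,\cdot\rangle$. Its kernel consists of the real Jacobi fields.

\begin{lem}\label{open}
Assume (\ref{H}), and let $u^*$ be a nonradial solution with masses $\sigma^*$.
Then every $\sigma\in\cA$ near $\sigma^*$ belongs to a nonradial solution.
\end{lem}
\begin{proof}
By (\ref{crit}) and Proposition \ref{null}, $Z_1(u^*),\dots,Z_4(u^*)$ are a basis of
$\ker L_{u^*}$. Choose $g_1,\dots,g_4\in C_c^\infty(\R^2;\R^2)$ with
$\int\langle g_k,Z_l(u^*)\rangle=\delta_{kl}$. Consider the problem
\[\D u+Ae^u=\sum_kc_kg_k,\qquad\int\langle g_l,v-v^*\rangle=0\quad(l=1,\dots,4)\]
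for $(v,c)\in W^{2,m}(S^2)\times\R^4$, with the first equation written on the sphere
as in (\ref{sph}). Its linearization at $(v^*,0)$ is injective and has index $0$. The
implicit function theorem gives a solution $(v_b,c_b)$ for every $b$ near $b^*$.
The corresponding $u_b$ is smooth, satisfies the hypotheses of Proposition
\ref{RP}, and tends to $u^*$ in $C^1_{\rm loc}$ as $b\to b^*$.

If $b=A\sigma-\one$ with $f(\sigma)=0$, Proposition \ref{RP} gives
\[\sum_kc_{b,k}\int\langle g_k,Z_l(u_b)\rangle=0,\qquad l=1,\dots,4.\]
The matrix of this system is close to the identity. Hence $c_b=0$, and $u_b$ is a
solution with masses $\sigma$. For the same reason the $Z_l(u_b)$ are independent,
so $u_b$ is nonradial.
\end{proof}

\noindent{\it Proof of Theorem \ref{Main1}.}
Suppose that there is a nonradial solution, with masses $\hat\sigma$. By
(\ref{crit}) and Proposition \ref{null} it has $b_1+b_2>2$. So
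$\hat\sigma\ne\sigma^\circ$, and $\hat\sigma\in\Gamma$ by Lemma \ref{arc}. The closed
subarc $\Gamma'$ from $\hat\sigma$ to $\sigma^\circ$ is contained in $\Gamma$. Let
$E\subset\Gamma'$ be the set of points which belong to nonradial solutions.

The set $E$ is open in $\Gamma'$ by Lemma \ref{open}. To see that it is closed, let
$u^k$ be nonradial solutions whose masses converge in $\Gamma'$. By Proposition
\ref{cpt} we may assume that they converge to a solution $u$ with the limiting
masses, and have uniform decay. By dominated convergence $L_{u^k}\to L_u$ in
operator norm, for $m$ close to $1$. The dimension of the kernel is upper
semicontinuous, so $u$ has nullity at least $4$. By Proposition \ref{null}, $u$ is
nonradial.

Hence $E=\Gamma'$, and there is a nonradial solution with $b=\one$. This contradicts
Proposition \ref{null} and (\ref{crit}). We have proved (i), and (iii) follows from
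Proposition \ref{null}.

By (i), every solution is some $u^t$, up to translation and dilation. If
$\sigma'(t)=0$, then $\partial_tu^t$ is a radial Jacobi field by Lemma \ref{radial}.
By (iii) it is a multiple of $Z_3$. This is impossible, because at the origin the two
fields have the values $(0,-1)$ and $(2,2)$. So $\sigma(t)$ moves strictly
monotonically along $\cA$. It passes through $\sigma^\circ$, by (\ref{round}). Lemma
\ref{radial}(b), and the same statement with the indices exchanged, give
\[\lim_{t\to+\infty}\sigma_2(t)=1+q,\qquad\lim_{t\to-\infty}\sigma_1(t)=1+p .\]
By Lemma \ref{arc}, $t\mapsto\sigma(t)$ is a bijection from $\R$ onto $\Gamma$. This
proves (ii). \qed

\medskip

\noindent{\it Proof of Theorem \ref{Main2}.}
By symmetry let $q>1$. Then $p<1$ and $pq<4$. We show that nonradial solutions
bifurcate from the family $u^t$.

Let $\varphi$ be the polar angle. For $k\ge1$ let $T_k(t)$ be the compact operator
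$\psi\mapsto(-\D)^{-1}A(e^{u^t}\psi)$ on functions $\psi=g(r)\cos k\varphi$. It is
symmetric and positive for the inner product
$\int(q\rho_1\psi_1\psi_1'+p\rho_2\psi_2\psi_2')$. On the radial factor, $(-\D)^{-1}$
has the kernel $\frac1{2k}\min\{r/r',r'/r\}^k$ with respect to $r'dr'$. If we change
the sign of the second component, all entries of $A$ become positive. By the
Perron--Frobenius theorem, the largest eigenvalue $\Lambda_k(t)$ of $T_k(t)$ is simple
and strictly decreasing in $k$. All eigenvalues depend continuously on $t$.

Let $u^{t_0}$ be round. The eigenvalues of $T_2(t_0)$ are those of
$A\diag(\sigma^\circ)$ divided by $l(l+1)$, with $l\ge2$. This matrix has the
eigenvalues $2$ and $2(\sigma_1^\circ+\sigma_2^\circ-1)$. The second is less than $6$
precisely when $p+q+2pq<4$. So $\Lambda_2(t_0)<1$.

On the other hand, test vectors with vanishing first component give
\[\Lambda_2(t)\ge\sup_g\frac{\int2r^2\rho_2\,g^2\,ds}{\int(g_s^2+4g^2)\,ds},
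\qquad s=\log r .\]
Let $\gamma=1+q$ and $\nu=2/\gamma<1$. The function $g=\sech^\nu(\gamma s)$ solves
\[-g_{ss}+4g=\nu(\nu+1)\gamma^2\sech^2(\gamma s)\,g .\]
Lemma \ref{radial}(a) and Fatou's lemma now give
\[\liminf_{t\to+\infty}\Lambda_2(t)\ge\frac2{\nu(\nu+1)}>1 .\]
Let $t_*=\inf\{t>t_0:\Lambda_2(t)>1\}$. At $t_*$ we have $\Lambda_2=1$, and all other
eigenvalues of $T_2,T_4,\dots$ are less than $1$. So we can choose $t_1>t_*$ such that
$\Lambda_2(t_1)>1$ while all the others are still less than $1$.

Let $\mathcal E$ be the space of functions in $C(S^2;\R^2)$ which are even in $x$ and
in $y$. Let $Gg$ be the solution of $-\D_{S^2}(Gg)=g-\frac1{4\pi}\int_{S^2}g$ which
vanishes at $z=0$. On $\mathcal E\times(0,\infty)^2$ consider the map
\[\Phi_t(v,b)=\Big(G\big(A(h_be^v)\big)+(0,-t),\ \
\frac1{4\pi}\int_{S^2}A(h_be^v)-\one\Big).\]
It is $C^1$ and compact on bounded sets on which $b_1,b_2$ stay away from $0$. Its
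fixed points are the even solutions of (\ref{sys}) with $u(0)=(0,-t)$, and the $u^t$
form a continuous branch of them.

Along this branch the derivative of $\Phi_t$ splits into two blocks. The first acts
on the radial variations of $v$ and the variations of $b$. It never has the
eigenvalue $1$, since a radial solution of (\ref{lin}) which vanishes at $0$ is zero.
So its contribution to the fixed point index does not depend on $t$. The second block
is the sum of $T_2(t),T_4(t),\dots$. It contributes $+1$ at $t_0$ and $-1$ at $t_1$.

By the homotopy invariance of the Leray--Schauder degree (see \cite{Ra}), there are
fixed points off the branch for some $t\in[t_0,t_1]$. They are not radial about $0$,
by uniqueness for the initial value problem. Being even, they are not radial about any
other point either. \qed

\begin{coro}
Under (\ref{H}), the space of solutions of (\ref{sys}) is parametrized by
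$\R^2\times(0,\infty)\times\Gamma$, through the center, the scale and the masses.
\end{coro}

\begin{coro}
Assume (\ref{H}). If both metrics $e^{u_i}|dz|^2$ of a solution extend to smooth
metrics on $S^2$, then $u$ is given by (\ref{round}). In particular the two metrics
are proportional and have constant curvature.
\end{coro}
\begin{proof}
The assumption gives $b=\one$, that is, $\sigma=\sigma^\circ$. Apply Theorem
\ref{Main1}(ii).
\end{proof}

\end{document}
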